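\documentclass[12pt]{article}

\title{The KPZ Threshold for Exclusion Processes with Long Jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Av}{\mathbf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\seq}[1]{\texttt{#1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\maketitle
\begin{abstract}
  Consider a stationary exclusion process on $\Z$ with non-zero drift, whose
  jump rates decrease with the length of the jump. We show that it converges
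  to the KPZ fixed point if and only if jumps longer than $r$ have total rate
  $o(r^{-3/2})$. For rates $c_\pm|k|^{-1-\alpha}$ the condition is
  $\alpha>3/2$, which allows infinite variance. At $\alpha=3/2$ the scaling
  limits are different, and we prove that they tend to the KPZ fixed point as
  the drift grows, as conjectured by Gon\c{c}alves and Jara. The main tool is
  a correlation inequality derived from a randomized form of Angel's
  collapsing procedure.
\end{abstract}

\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%

In the exclusion process with rates $p$, each site of $\Z$ holds at most one
particle, and a particle at $x$ jumps to $x+k$ at rate $p(k)$ provided that
site is vacant. The product measure of any density is stationary (see
\cite{liggett} for background). If the only jump is one step to the right we
get the totally asymmetric process, or TASEP. Its current has fluctuations of
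order $t^{1/3}$, which are correlated over distances of order $t^{2/3}$, and
their scaling limit is the KPZ fixed point \cite{MQR}. The limit is unchanged
if steps to the left are allowed at a smaller rate \cite{QS,ACH}.

Our question is how long the jumps can be before this limit is lost. The
standard example is
\begin{equation}\label{eq:power}
p(k)=c_+k^{-1-\alpha},\qquad p(-k)=c_-k^{-1-\alpha}\qquad(k\ge1),
\end{equation}
with $c_+\ne c_-$. No exact formulas are known for this process. For
$\alpha<2$ a lone particle spreads over a distance $t^{1/\alpha}$, so one
expects a transition at $\alpha=3/2$. Bernardin, Gon\c{c}alves and Sethuraman
\cite{BGS} found evidence for it in the variance of occupation times, and
predicted that the short range KPZ behaviour holds for all $\alpha>3/2$.
Gon\c{c}alves and Jara \cite{GJ} proved that the density fluctuations are
Gaussian for $\alpha<3/2$. At $\alpha=3/2$ they showed that the limit points
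are energy solutions of a fractional Burgers equation
\begin{equation}\label{eq:burgers}
dY=\mathcal AY\,dt+m\nabla Y^2\,dt+\sqrt{2\rho(1-\rho)(-\mathcal S)}\,dW .
\end{equation}
Here $\rho$ is the density, $m$ is the drift of $p$, and $\mathcal A$ is a
$3/2$-stable generator with symmetric part $\mathcal S$. This equation has the
same scaling exponents as the KPZ fixed point. They conjectured
\cite[Section~6.1]{GJ} that its solutions, with time suitably rescaled,
converge to the KPZ fixed point as $m\to\infty$. For $3/2<\alpha<2$ the
scaling limits of \cite{GJ,CCGO} require the asymmetry to vanish with the
scale.

We prove convergence to the KPZ fixed point at fixed rates for all
$\alpha>3/2$, as part of a necessary and sufficient condition on the tail of
$p$. We also prove the conjecture of Gon\c{c}alves and Jara, for the solutions
of \eqref{eq:burgers} that arise from exclusion processes. All our results
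concern the stationary process.

\medskip

The closest earlier method is comparison with the TASEP through Dirichlet
forms. Quastel and Valk\'o \cite{QV} used it to obtain the order of the
diffusivity for finite range rates. Quastel and Sarkar \cite{QS} used it to
obtain the KPZ fixed point for certain perturbations of the TASEP (see
\cite{DZ} for the precise scope). The constants in such comparisons involve
$\sum k^2p(k)$, which is infinite for $\alpha\le2$. We get around this by
adding symmetric nearest neighbour jumps at a large rate $K$, which masks the
long jumps and can only increase the fluctuations. We then have to show that
the added jumps are themselves harmless. To reach $\alpha=3/2$, this is needed
for $K$ as large as a small multiple of $t^{1/3}$.

This is where collapsing enters. Angel \cite{angel} obtained the stationary
measure of the 2-type TASEP by collapsing one uniform set of particles onto
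another. The weight of a state is then a count of dominated sequences, and so
it is monotone in the domination order. We use a weight of the same kind to
measure the effect of a single step on a future height. The effect of the step
on a past height is a weight for the opposite order. The two effects are
therefore negatively correlated, and this gives a bound that is uniform in $K$.

\section{Definitions and Results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A non-zero drift can be made equal to 1 by a reflection and a change of the
unit of time.

\begin{defn}
A {\em kernel} is a function $p:\Z\setminus\{0\}\to[0,\infty)$ with
$\sum|k|p(k)<\infty$ and $\sum kp(k)=1$. Its {\em tail} is
$\bar p(r)=\sum_{|k|>r}p(k)$. Rates $p$ are {\em monotone} if $p(k)$ and
$p(-k)$ are both non-increasing in $k\ge1$.
\end{defn}

The TASEP has kernel $\delta_1$, and we mark its quantities with a subscript 1.
Fix $\rho\in(0,1)$, and put $\chi=\rho(1-\rho)$ and $v=1-2\rho$. Let $\eta_t$
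be the process started from the product measure of density $\rho$. Its
{\em height} $h_t$ is defined by $h_0(0)=0$, by $h_t(x-1)-h_t(x)=\eta_t(x)$,
and by the rule that $h_t(x)-h_0(x)$ is the net number of jumps over the bond
$(x,x+1)$. The mean $\E h_t(z)=\chi t-\rho z$ is the same for all kernels. Let
\[
V_p(z,t)=\Var h_t(z),\qquad \sigma_p=\sqrt{V_p},
\]
and define the rescaled height by
\[
H^\ell_t(x)=\frac{h_s(z)-\E h_s(z)}{\sqrt\ell},
\qquad s=\ell^{3/2}t,\quad z=\lfloor vs+\ell x\rfloor .
\]
Let $X_t$ be the position of a second class particle started at 0. Coupling two
initial states that differ only at 0 gives the usual identity
\begin{equation}\label{eq:second}
\Cov(\eta_t(x),\eta_0(0))=\chi\,\P(X_t=x).
\end{equation}

We use the following facts about the TASEP. Convergence of fields always refers
to finite dimensional distributions, jointly in space and time.
\begin{itemize}
\item[(A)] As $\ell\to\infty$, $H^\ell$ converges to
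  $\cH_t(x)=-\sqrt{\chi/2}\;\mathfrak h_{\sqrt{8\chi}\,t}(x)$, where
  $\mathfrak h$ is the KPZ fixed point started from a two-sided Brownian motion
  of variance $2|x|$. See \cite{MQR} for $\rho=1/2$ and \cite{DV,ACH} for
  general $\rho$.
\item[(B)] $V_1(z,t)=\chi\,\E|X_t-z|$ and $\E(X_t-vt)^2\le C(1+t^{4/3})$
  \cite{BS}.
\item[(C)] $t^{-2/3}(X_t-vt)$ converges in law to a variable $\cX$, whose
  density is given by the Pr\"ahofer--Spohn scaling function \cite{FS,BFP}. By
  (B), $\E\cX^2<\infty$.
\end{itemize}

\begin{thm}\label{thm:main}
For a monotone kernel $p$ the following are equivalent.
\begin{itemize}
\item[(i)] $r^{3/2}\bar p(r)\to0$ as $r\to\infty$.
\item[(ii)] $H^\ell$ converges to $\cH$ as $\ell\to\infty$.
\item[(iii)] $t^{-2/3}(X_t-vt)$ converges in law to $\cX$.
\end{itemize}
The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(i) hold for all kernels.
\end{thm}

For example, take the rates \eqref{eq:power} with $\alpha>3/2$, normalized to
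have drift 1. Then $(\E h_t(z)-h_t(z))/(\chi^{2/3}t^{1/3})$, with
$z=\lfloor vt\rfloor$, converges to the Baik--Rains distribution, which is the
law of $\mathfrak h_1(0)$.

For the critical case, let $\pi$ be given by \eqref{eq:power} with $\alpha=3/2$
and any $c_\pm\ge0$ that are not both 0. Let $m_0$ be its drift. For
$m>\max(m_0,0)$ the rates $\pi+(m-m_0)\delta_1$ have drift $m$ and the same
tails as $\pi$. Slowing time by a factor $m$ gives the monotone kernel
\[
p_m=\big(\pi+(m-m_0)\delta_1\big)/m .
\]

\begin{thm}\label{thm:critical}
For the kernel $p_m$, every sequence $\ell\to\infty$ has a subsequence along
which $H^\ell$ converges. Let $\cH^{(m)}$ be any such limit.
\begin{itemize}
\item[(a)] As $m\to\infty$, $\cH^{(m)}$ converges to $\cH$. Each finite
  dimensional characteristic function converges at rate $O(m^{-1/5})$.
\item[(b)] There are no $m$ and $c>0$ for which $\cH^{(m)}$ has the law of
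  $(\cH_{ct})_{t\ge0}$.
\end{itemize}
\end{thm}

The fields $Y_t=-\partial_x\cH^{(m)}_{mt}$ are the limits of the density
fluctuations. These are the solutions of \eqref{eq:burgers} constructed in
\cite{GJ} (see Section~6.3 there for rates that are not pure powers). Part (a)
is thus the conjecture for these solutions. We neither use nor prove uniqueness
for \eqref{eq:burgers}. Since the Baik--Rains law is not Gaussian, it also
follows that for large $m$ the critical limits are neither Gaussian nor the KPZ
fixed point.

The convergence in both theorems comes from one estimate. The strength of the
long jumps at scale $\ell\ge1$ is measured by
\[
\eps_p(\ell)=\ell^{-1/2}\sum_k|k|\min(|k|,\ell)\,p(k).
\]

\begin{thm}\label{thm:bound}
Let $A\ge1$ and $\ell\ge1$, and let $p$ be a monotone kernel with
$\eps=\eps_p(\ell)\le A$. If $t\le A\ell^{3/2}$ and $|z-vt|\le A\ell$, then
\begin{equation}\label{eq:bound}
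0\le V_p(z,t)-V_1(z,t)\le C\eps^{1/5}\ell ,
\end{equation}
where $C$ depends only on $\rho$ and $A$. Moreover, for any finite sum
$\Theta=\sum_j\theta_jH^\ell_{t_j}(x_j)$ with real coefficients,
\[
\big|\E_pe^{i\Theta}-\E_1e^{i\Theta}\big|\le C'\eps^{1/5},
\]
where $C'$ depends only on $\rho$, $A$ and the $\theta_j,t_j,x_j$.
\end{thm}

Section~\ref{sec:collapse} contains the combinatorial part of the argument,
ending with the correlation inequality. In Section~\ref{sec:cycle} we use it to
compare different kernels on a cycle. Section~\ref{sec:line} passes to $\Z$ and
proves the three theorems, and Section~\ref{sec:open} lists some remaining
questions.

\section{Collapsing and dominated paths}\label{sec:collapse}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next there are $n$ particles on the cycle $\Z_N$, with
$2\le n\le N-2$, and all jumps are shorter than $N/2$. A {\em path} is a
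function $h:\Z\to\Z$ with $\eta(x)=h(x-1)-h(x)\in\{0,1\}$ and $h(x+N)=h(x)-n$.
Paths are ordered pointwise. A jump from $x$ to $y>x$ raises $h$ by one on
$[x,y)+N\Z$, and the opposite jump lowers it. Let $L_k$ be the generator of
jumps by $k$ at rate one, and let $P^p_t$ be the semigroup of
$L_p=\sum p(k)L_k$. The time reversal of the stationary process has rates
$p^*(k)=p(-k)$.

A {\em step at $x$} is a jump from $x$ to $x+1$. Write $\nabla_xf(h)$ for the
change in $f$ caused by this step, and set it to 0 if the step is impossible.
If a function of $h$ depends only on $\eta$, then $\Av$ denotes its average over
the $\binom Nn$ configurations. A given step is possible with probability
$\chi_N=\frac{n(N-n)}{N(N-1)}\le\frac12$.

Call a real function $G$ {\em additive} if $G(h+1)=G(h)+1$. The semigroups
preserve this property. Every additive function satisfies
\begin{equation}\label{eq:mass}
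\sum_{x\in\Z_N}\Av\,\nabla_xG=\Av\,L_1G=\chi_N .
\end{equation}
Indeed, this holds for $G=h(0)$. Any other additive function differs from
$h(0)$ by a function of $\eta$, and the uniform measure is stationary.

We first break a long jump into steps in a way that respects the uniform
measure.

\begin{lemma}\label{lem:route}
Fix $x$ and $k\ge1$. For each path $h$ in which the jump from $x$ to $x+k$ is
possible, this jump can be written as a chain $h=h^0<h^1<\dots<h^k$ with one
step at each of $x,\dots,x+k-1$, so that the following holds. For each $j$, the
map taking $h$ to the path just before the step at $x+j$ is a bijection onto the
paths in which that step is possible. It commutes with adding constants.
\end{lemma}

\begin{proof}
Take $x=0$, and let the sites $0,\dots,k$ read
$\seq{1}\,y_1\dots y_{k-1}\seq{0}$. For $k=1$ there is nothing to do. Otherwise
we proceed recursively. If $y_{k-1}=0$, use the chain for the jump from 0 to
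$k-1$, followed by the step at $k-1$. If $y_{k-1}=1$, make the step at $k-1$
first, and then use that chain. We claim that just before the step at $j$ the
sites read
\[
y_j\,y_1\dots y_{j-1}\;\seq{10}\;y_{j+1}\dots y_{k-1},
\]
where the part before \seq{10} is empty if $j=0$. For $j=k-1$ this is immediate
in both cases. For $j<k-1$ it follows by induction, since in both cases site $k$
holds $y_{k-1}$ while the shorter chain is carried out. Each map therefore
rearranges the $y$'s in a fixed way and changes nothing outside the interval.
\end{proof}

For example, the jump from \seq{10100} to \seq{00101} passes through
\seq{10010}, \seq{01010} and \seq{00110}.

The next lemma is our only use of the monotonicity of the rates. Couplings of
this kind were used in the study of blocking measures \cite{BLM}.

\begin{lemma}\label{lem:mono}
If $p$ is monotone, then the processes started from paths $h\le h'$ can be
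coupled so that they stay ordered. In particular $P^p_t$ and $P^{p^*}_t$
preserve increasing functions.
\end{lemma}

\begin{proof}
Label the particles $u_i$ and the vacant sites $w_j$ of $h$ by the conditions
\[
u_i\le z\iff h(z)<i,\qquad w_j\le z\iff h(z)+z\ge j ,
\]
and likewise for $h'$. Then $u_i\le u_i'$ and $w_j'\le w_j$. Translation by $N$
takes the pair of labels $(i,j)$ to $(i-n,j+N-n)$, and we identify such pairs.
Give each pair two independent Poisson processes of points
$(t,y)\in[0,\infty)^2$, one for jumps to the right and one for jumps to the
left. At such a point, particle $i$ jumps to vacancy $j$ if the direction is
correct and $y<p(w_j-u_i)$. Labels are then recomputed. Each of the two paths
has the correct law.

A point for a right jump raises each height by at most one. So it can break the
order only at a $z$ with $h(z)=h'(z)$, where $h(z)$ is raised. In that case
$u_i\le z<w_j$, and as the heights agree at $z$, also $u_i'\le z<w_j'$. Hence
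$0<w_j'-u_i'\le w_j-u_i$, and by monotonicity $h'(z)$ is raised as well.
Similarly, if a left jump lowers $h'(z)=h(z)$, then $w_j\le z<u_i$ and
$0<u_i-w_j\le u_i'-w_j'$, so $h(z)$ is lowered as well.
\end{proof}

We now turn to collapsing. In Angel's procedure \cite{angel} a set $T$ of sites
is blocked, and each particle of a set $S$ is pushed left until it finds a free
site. Take for $S$ the particles of a path $h$, and for $T$ the vacant sites of
another path $b$. By conservation of particles, the number pushed over the bond
$(x,x+1)$ is
\[
h(x)-b(x)-\min(h-b).
\]
Thus the collapse is encoded by $\min(h-b)$, and the relation $h\ge b$ is the
domination order on binary sequences. To allow for left jumps we randomize this
minimum. (Martin \cite{martin} randomized the collapse itself for the same
purpose.) Fix $K>0$ and let
\[
a=(1+K)\delta_1+K\delta_{-1},\qquad q=K/(1+K).
\]

\begin{defn}
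For a path $b$ and $i\in\Z$, let $x_i$ be the point with $b(x_i)=i>b(x_i+1)$.
Let $\xi_1,\dots,\xi_n$ be independent, with $\P(\xi_i\ge k)=q^k$ for $k\ge0$.
The {\em collapsing height} of $h$ over $b$ is
\[
G_b(h)=\E\min_{1\le i\le n}\big(h(x_i)-i-\xi_i\big).
\]
\end{defn}

The particles of $b$ are at the sites $x_i+1$. We have $x_{i+1}<x_i$, and
$h(x_i)-i$ has period $n$ in $i$. For $q=0$ we would get $G_b(h)=\min(h-b)$.
Clearly $G_b$ is increasing and additive. The point of the definition is that
the dynamics can be transferred from $h$ to $b$. This is a duality of the type
found in \cite{schutz,BCS}, and we verify the version that we need.

\begin{lemma}\label{lem:dual}
We have $P^a_tG_b(h)=\E\,G_{b_t}(h)$, where $b_t$ is the process with rates
$a^*$ started from $b$.
\end{lemma}

\begin{proof}
Let $e_i=h(x_i)-i+1$ and $\tilde R(h,b)=\prod_{i=1}^n(1-q^{e_i})$. Checking the
four values of $(\eta(x),\eta(x+1))$ gives
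\[
L_aq^{h(x)}=(1+K)\big(q^{h(x-1)}-q^{h(x)}\big)
            +K\big(q^{h(x+1)}-q^{h(x)}\big).
\]
A nearest neighbour jump of $h$ changes at most one factor of $\tilde R$. So
applying $L_a$ to $\tilde R$ in the variable $h$ has the same effect as moving
each $x_i$ left at rate $1+K$ and right at rate $K$, with exclusion ignored.

The moves forbidden by exclusion come in pairs, one pair for each $i$ modulo $n$
with $x_{i+1}=x_i-1$. Put $\beta=q^{h(x_i)-i+1}$ and $\beta'=q^{h(x_i-1)-i+1}$.
The two factors involved are $1-\beta$ and $1-\beta'/q$. The pair of moves
contributes the product of the other factors, times $1+K$, times
\[
(\beta-\beta')(1-\beta'/q)+(\beta'-\beta)(1-\beta)
=(\beta-\beta')(\beta-\beta'/q).
\]
This is 0, because $\beta'\in\{\beta,q\beta\}$. Hence
\begin{equation}\label{eq:dual}
L_a^{(h)}\tilde R=L_{a^*}^{(b)}\tilde R ,
\end{equation}
where the superscripts show the variable acted on.

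Let $R(h,b)$ be the probability that the minimum defining $G_b(h)$ is
non-negative. It equals $\tilde R$ if all $e_i>0$, and is 0 otherwise. The
sequence $e_i$ is periodic and $e_{i+1}\ge e_i-1$. So if $\tilde R\ne0$, the
$e_i$ are all positive or all negative. One move of $h$ or $b$ changes at most
one of $e_1,\dots,e_n$, and only by one. As $n\ge2$, the pair $(h,b)$ and its
neighbours cannot include both an all positive and an all negative case. On this
set, then, either $R=\tilde R$ or $R=0$, and \eqref{eq:dual} holds for $R$.

Finally,
\[
G_b(h)=\sum_{k\ge1}R(h-k,b)-\sum_{k\le0}\big(1-R(h-k,b)\big),
\]
and the sums converge absolutely, so \eqref{eq:dual} holds for $G_b(h)$. The two
generators commute, and are bounded on functions of at most linear growth.
Exponentiating gives the claim.
\end{proof}

Let $b^z(x)=b(x-z)$ denote the translates of $b$. For functions $f,g$ define
\[
D(f,g)=\sum_{x\in\Z_N}\Av[\nabla_xf\,\nabla_xg].
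\]
The following is the key inequality. Note that its right side does not depend on
$K$.

\begin{lemma}\label{lem:key}
Let $F(h)=h(0)$. For every path $b$ and all $s,u\ge0$,
\[
\sum_{z\in\Z_N}D\big(P^{\delta_{-1}}_sF,\;P^a_uG_{b^z}\big)\le\chi_N .
\]
\end{lemma}

\begin{proof}
Write $F_s=P^{\delta_{-1}}_sF$ and $G^z_u=P^a_uG_{b^z}$. Fix $x$, and let
$\Lambda$ be the set of paths with $h(x-1)=1$ and $h(x)=h(x+1)=0$. These
represent the configurations in which the step at $x$ is possible. The set
$\Lambda$ is closed under pointwise maxima and minima, so it is a finite
distributive lattice.

For fixed $b$ and $\xi$, the step at $x$ raises $\min_i(h(x_i)-i-\xi_i)$ exactly
when the minimum is attained by a single index, and its point $x_i$ equals $x$
modulo $N$. This event is increasing on $\Lambda$. By Lemma~\ref{lem:dual},
$G^z_u$ is an average of such minima. Thus $\nabla_xG^z_u$ is increasing on
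$\Lambda$.

Under the rates $\delta_{-1}$, an attempted jump over $(y,y+1)$ replaces $h(y)$
by $\max(h(y+1),h(y-1)-1)$. Given the attempts, the height at 0 at time $s$ is
therefore $\max_{0\le y<N}(h(y)+c_y)$, for some $c_y\in\Z\cup\{-\infty\}$ that
do not depend on $h$. The step at $x$ raises this maximum exactly when $x$
attains it, which is a decreasing event on $\Lambda$. Thus $\nabla_xF_s$ is
decreasing on $\Lambda$.

By the FKG inequality \cite{FKG}, an increasing and a decreasing function are
negatively correlated under the uniform measure on $\Lambda$. Hence
\[
\Av[\nabla_xF_s\,\nabla_xG^z_u]\le
\chi_N^{-1}\,\Av[\nabla_xF_s]\;\Av[\nabla_xG^z_u].
\]
By translation invariance and \eqref{eq:mass},
$\sum_z\Av\nabla_xG^z_u=\sum_y\Av\nabla_yG^0_u=\chi_N$. Now sum over $x$ and
apply \eqref{eq:mass} to $F_s$.
\end{proof}

\section{Comparing kernels on the cycle}\label{sec:cycle}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

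The process now starts from the uniform configuration, and $V_p$ and $\sigma_p$
refer to the cycle. Say that $f$ has {\em frequency} $\theta$ if
$f(h+1)=e^{i\theta}f(h)$. If $f$ and $g$ have opposite frequencies, then
$\Av[f\,L_pg]=\Av[g\,L_{p^*}f]$.

For a chain from Lemma~\ref{lem:route}, write $d_jf=f(h^j)-f(h^{j-1})$. Let
$I_{x,k}$ be the indicator that the jump from $x$ to $x+k$ is possible. For
$k\ge1$ define
\[
Q_k(f,g)=\sum_{x}\Av\Big[I_{x,k}\sum_{i<j}d_if\,d_jg\Big],\qquad
Q_{-k}(f,g)=\sum_{x}\Av\Big[I_{x,k}\sum_{i\ge j}d_if\,d_jg\Big],
\]
and let $Q_p=\sum p(k)Q_k$. Like $D$, these forms make sense if $f,g$ are both
additive or have opposite frequencies. We have $Q_1=0$ and $Q_{-1}=D$, so that
$Q_{\delta_1}=0$ and $Q_a=KD$. The bijections of Lemma~\ref{lem:route} give
\begin{equation}\label{eq:diag}
\sum_x\Av\Big[I_{x,k}\sum_jd_jf\,d_jg\Big]=kD(f,g).
\end{equation}

\begin{lemma}\label{lem:Q}
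If $f,g$ have opposite frequencies, then for any kernel $p$,
\begin{equation}\label{eq:Q}
\Av[f\,L_pg]=\Av[f\,L_1g]-Q_p(f,g).
\end{equation}
If $F,G$ are additive, then
\begin{equation}\label{eq:sector}
|Q_k(F,G)|\le k^2\sqrt{D(F,F)D(G,G)} ,
\end{equation}
and if they are also increasing, then
\begin{equation}\label{eq:long}
0\le Q_k(F,G)\le|k|\chi_N .
\end{equation}
\end{lemma}

\begin{proof}
For $k\ge1$, telescoping along a chain gives
\[
f(h^0)\big(g(h^k)-g(h^0)\big)
=\sum_jf(h^{j-1})\,d_jg-\sum_{i<j}d_if\,d_jg .
\]
Averaging and using the bijections, we get
$\Av[fL_kg]=k\Av[fL_1g]-Q_k(f,g)$. Since $\Av[gL_1f]=-\Av[fL_1g]-D(f,g)$, it
follows that
\[
\Av[fL_{-k}g]=\Av[gL_kf]=-k\Av[fL_1g]-kD(f,g)-Q_k(g,f).
\]
By \eqref{eq:diag} the last two terms add up to $-Q_{-k}(f,g)$. Summing against
$p$ proves \eqref{eq:Q}.

Both double sums in the definition of $Q_{\pm k}$ are bounded in absolute value
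by $(\sum_i|d_iF|)(\sum_j|d_jG|)$. Cauchy--Schwarz and \eqref{eq:diag} then give
\eqref{eq:sector}. If $F,G$ are increasing, all the terms are non-negative. Also
$\sum_id_iF\le1$, because $h^k\le h^0+1$. The average of $I_{x,k}\sum_jd_jG$,
summed over $x$, is $k\chi_N$ by the bijections and \eqref{eq:mass}. This gives
\eqref{eq:long}.
\end{proof}

Next we change the kernel gradually in time. The second part of the following
lemma is modelled on Newman's inequality for associated variables
\cite{newman}. It reduces the comparison of laws to a comparison of variances.

\begin{lemma}\label{lem:interp}
(a) Let $p,p'$ be kernels, let $F,G$ be additive, and let $Z=G(h_t)-F(h_0)$.
Then
\[
\Var_pZ-\Var_{p'}Z
=2\int_0^t(Q_p-Q_{p'})\big(P^{p^*}_sF,\,P^{p'}_{t-s}G\big)\,ds .
\]
(b) Let $p$ be a monotone kernel, and let
$\Theta=\sum_{j=0}^d\theta_jh_{t_j}(z_j)$ with $0\le t_0\le\dots\le t_d$ and
$\sum\theta_j=0$. Then
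\[
\big|\E_pe^{i\Theta}-\E_1e^{i\Theta}\big|\le\frac12\sum_{j<k}
|\theta_j\theta_k|\,(V_p-V_1)(z_k-z_j,\,t_k-t_j).
\]
\end{lemma}

\begin{proof}
Consider any sum $\Theta=\sum\theta_jF_j(h_{t_j})$ with additive $F_j$ and
$\sum\theta_j=0$. Let $\Phi(s)$ be the expectation of $e^{i\Theta}$ when the
kernel is $p$ before time $s$ and $p'$ after it. This is continuous in $s$. For
$s$ different from the $t_j$, the Markov property and time reversal give
$\Phi(s)=\Av[f_sg_s]$. Here $f_s(h)$ is the expectation of the factors of
$e^{i\Theta}$ with $t_j<s$, for the process with rates $p^*$ run backwards from
$h$ at time $s$. Likewise $g_s(h)$ is the expectation of the remaining factors,
for the process with rates $p'$ run forwards. These two functions have opposite
frequencies, and $\partial_sf_s=L_{p^*}f_s$ and $\partial_sg_s=-L_{p'}g_s$. By
\eqref{eq:Q},
\begin{equation}\label{eq:Phi}
\Phi'(s)=\Av[f_s\,(L_p-L_{p'})g_s]=-(Q_p-Q_{p'})(f_s,g_s).
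\end{equation}

For (a) take $\Theta=\theta Z$. As $\theta\to0$ we have
\[
\nabla_xf_s=-i\theta\nabla_xP^{p^*}_sF+O(\theta^2),\qquad
\nabla_xg_s=i\theta\nabla_xP^{p'}_{t-s}G+O(\theta^2).
\]
Integrate \eqref{eq:Phi} over $[0,t]$ and expand in $\theta$. The first order
terms show that the two means of $Z$ agree, and the second order terms give (a).

For (b) take $p'=\delta_1$ and $F_j(h)=h(z_j)$. Couple the processes started
from two paths that differ by a step as in Lemma~\ref{lem:mono}. Since
$|e^{iy}-e^{iy'}|\le|y-y'|$, we get
\[
|\nabla_xf_s|\le\sum_{t_j<s}|\theta_j|\,\nabla_xP^{p^*}_{s-t_j}F_j,\qquad
|\nabla_xg_s|\le\sum_{t_k>s}|\theta_k|\,\nabla_xP^{\delta_1}_{t_k-s}F_k .
\]
The form $Q_p$ is a non-negative combination of products of such increments.
Therefore
\[
|\Phi'(s)|\le\sum_{t_j<s<t_k}|\theta_j\theta_k|\;
Q_p\big(P^{p^*}_{s-t_j}F_j,\,P^{\delta_1}_{t_k-s}F_k\big).
\]
Integrate, and apply (a) to each term.
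\end{proof}

To bound the variances we need two more definitions. For $r\ge1$, let $p^{(r)}$
be obtained from $p$ by deleting each rate $p(k)$ with $|k|>r$ and adding
$|k|p(k)$ to the rate at $\sgn k$. If $p$ is a monotone kernel, then so is
$p^{(r)}$. Next, let $\zeta_y$ be the number of vacant sites in $[1,y]$, and put
\[
U(\eta)=\E_\xi\min_{0\le y<n}(\zeta_y-\xi_y),
\]
with independent geometric $\xi_y$ as before. Write $\sd$ for standard
deviation.

\begin{lemma}\label{lem:three}
Let $p$ be a monotone kernel, and let $\Sigma_p=\sum k^2p(k)$. At any point
$(z,t)$ with $\sqrt{Kt}<N$,
\begin{align}
V_1\le V_p&\le V_{p^{(r)}}+t\sum_{|k|>r}|k|p(k),\label{eq:one}\\
\sigma_p&\le(1+\Sigma_p/K)\,\sigma_a,\label{eq:two}\\
\sigma_a&\le\sigma_1+2(Kt)^{1/4}+2\sd(U).\label{eq:three}
\end{align}
\end{lemma}

\begin{proof}
Let $F(h)=h(0)$ and $G(h)=h(z)$. By Lemma~\ref{lem:mono}, these functions remain
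increasing under the semigroup of any monotone rates. So
Lemma~\ref{lem:interp}(a) and \eqref{eq:long} give $V_p\ge V_1$. On increasing
additive functions,
\[
Q_p-Q_{p^{(r)}}=\sum_{|k|>r}p(k)\big(Q_k-|k|Q_{\sgn k}\big)
\le\chi_N\sum_{|k|>r}|k|p(k),
\]
and this gives the rest of \eqref{eq:one}.

For \eqref{eq:two}, let $\hat p=p+K(\delta_1+\delta_{-1})$. It is a monotone
kernel with $Q_{\hat p}-Q_p=KD$, so as before $V_p\le V_{\hat p}$. We compare
$\hat p$ with $a$ by an energy estimate in the spirit of \cite{QS}. Write
$F_s=P^{\hat p^*}_sF$ and $G_s=P^a_sG$. Under $a$, the process $G_{t-s}(h_s)$ is
a martingale in $s$, and the second moment of its total increment is
$\E\Var(h_t(z)\mid h_0)\le V_a$. Counting only the symmetric jumps of rate $K$ in
its quadratic variation, we get $2K\int_0^tD(G_s,G_s)\,ds\le V_a$. The same
argument for the time reversal of the process with kernel $\hat p$ gives
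$2K\int_0^tD(F_s,F_s)\,ds\le V_{\hat p}$. Since $Q_{\hat p}-Q_a=Q_p$, we obtain
from \eqref{eq:sector} and Cauchy--Schwarz that
\[
V_{\hat p}-V_a=2\int_0^tQ_p(F_s,G_{t-s})\,ds
\le\frac{\Sigma_p}{K}\,\sigma_{\hat p}\,\sigma_a .
\]
Dividing by $\sigma_{\hat p}+\sigma_a$ proves \eqref{eq:two}.

For \eqref{eq:three} we replace the height by a collapsing height. Let $b$ be
the path with $x_{-y}=y$ for $0\le y<n$, so that its particles form one block.
Since $h(y)+y=h(0)+\zeta_y$, we have
\[
G_{b^w}(h)=h(w)+U(\eta(w+\cdot)).
\]
Put $Z_w=G_{b^w}(h_t)-h_0(0)$. Apply Lemma~\ref{lem:interp}(a) with $\delta_1$
as the first kernel and $a$ as the second. This gives
\[
\Delta_w:=\Var_aZ_w-\Var_1Z_w
=2K\int_0^tD\big(P^{\delta_{-1}}_sF,\,P^a_{t-s}G_{b^w}\big)\,ds\ge0 .
\]
By Lemma~\ref{lem:key}, $\sum_{w\in\Z_N}\Delta_w\le2Kt\chi_N\le Kt$. With
$M=\lfloor\sqrt{Kt}\rfloor$, there is therefore a $w\in[z,z+M]$ with
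$\Delta_w\le Kt/(M+1)\le\sqrt{Kt}$. The configuration at time $t$ is uniform, so
$h_t(z)-h_t(w)$ is hypergeometric, with variance at most $M/4$. Under either
kernel, $\sd(Z_w)$ thus differs from $\sigma(z,t)$ by at most
$\frac12\sqrt M+\sd(U)$. Together with $\sd_aZ_w\le\sd_1Z_w+\sqrt{\Delta_w}$,
this proves \eqref{eq:three}.
\end{proof}

\section{The infinite setting}\label{sec:line}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use two standard approximations. In the graphical construction on $\Z$,
$|h_t(z)-h_0(z)|$ is at most the number of attempted jumps over one bond, which
is Poisson with mean $t\sum|k|p(k)$. The outcomes of these attempts depend on
a.s.\ finitely many earlier attempts and initial sites, since the backward
exploration is dominated by a branching process of finite rate. So if $p$ has
finite range, the joint law of finitely many heights on the cycle with
$n=\lfloor\rho N\rfloor$ converges to their law on $\Z$, together with second
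moments. For the same reason, the heights for $p^{(r)}$ converge to those for
$p$ as $r\to\infty$, again with second moments. In particular,
Lemma~\ref{lem:interp}(b) and \eqref{eq:one} hold on $\Z$ for all monotone
kernels, and \eqref{eq:two} holds for those of finite range.

\begin{coro}\label{cor:asep}
On $\Z$, for $K\ge1$, we have $\sigma_a\le\sigma_1+2(Kt)^{1/4}+CK$, where $C$
depends only on $\rho$.
\end{coro}

\begin{proof}
By \eqref{eq:three} it is enough to show that $\limsup_N\sd(U)\le CK$. Let $U'$
be defined like $U$, with the minimum restricted to $y\le K^2$. The term $y=0$
is non-positive, so
\[
0\le U'-U\le\sum_{K^2<y<n}\E_\xi(\xi_y-\zeta_y)_+
=K\sum_{K^2<y<n}q^{\zeta_y}.
\]
Sampling without replacement has smaller exponential moments than sampling with
replacement \cite{hoeffding}. Hence
\[
\Av\,q^{2\zeta_y}\le\big(1-(1-\rho)(1-q^2)\big)^y\le e^{-2cy/K}
\]
for some $c=c(\rho)>0$. The $L^2$ norm of $U'-U$ is thus at most $CK^2e^{-cK}$,
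which is bounded. The function $U'$ depends on at most $K^2$ sites, each of
which can change it by at most one. These sites become independent as
$N\to\infty$, so its limiting variance is at most $K^2$ by the Efron--Stein
inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
By (B) we have $\sigma_1\le C\sqrt\ell$ at the given point. The definition of
$\eps$ gives
\[
\Sigma_{p^{(\ell)}}\le\eps\sqrt\ell,\qquad
t\sum_{|k|>\ell}|k|p(k)\le A\eps\ell .
\]
Also $\eps\ge\ell^{-1/2}$, because $\sum|k|p(k)\ge1$. Take
$K=\eps^{4/5}\sqrt\ell$, which is at least 1. Then
$\Sigma_{p^{(\ell)}}/K\le\eps^{1/5}$, and both $(Kt)^{1/4}$ and $K$ are at most
$C\eps^{1/5}\sqrt\ell$. By \eqref{eq:two} and Corollary~\ref{cor:asep},
\[
\sigma_{p^{(\ell)}}\le(1+\eps^{1/5})\big(\sigma_1+C\eps^{1/5}\sqrt\ell\big).
\]
Squaring and using \eqref{eq:one} proves \eqref{eq:bound}.

The means of the heights do not depend on the kernel, so the centering in
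$H^\ell$ does not affect the difference of characteristic functions in absolute
value. Add to $\Theta$ the multiple of $h_0(0)=0$ that makes the coefficients
sum to zero. The coefficients of the heights are $O(\ell^{-1/2})$, and any two
of the points are related as in \eqref{eq:bound}, with a larger $A$. The second
claim now follows from Lemma~\ref{lem:interp}(b).
\end{proof}

For the converse statements we look at the second class particle. Write
$X^\ell_t=(X_s-vs)/\ell$ with $s=\ell^{3/2}t$.

\begin{lemma}\label{lem:second}
Let $p$ be any kernel. If $H^\ell$ converges to $(\cH_{ct})_{t\ge0}$ along some
sequence of $\ell$, then along this sequence $X^\ell_t$ converges in law to
$(ct)^{2/3}\cX$ for each $t>0$.
\end{lemma}

\begin{proof}
Let $x<x'$ and $y<y'$. By \eqref{eq:second},
\[
\Cov\big(H^\ell_t(x')-H^\ell_t(x),\,H^\ell_0(y')-H^\ell_0(y)\big)
=\chi\,\E\,\phi(X^\ell_t)+O(1/\ell),
\]
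where $\phi(u)$ is the length of $[x,x']\cap[y+u,y'+u]$. Both increments are
normalized binomial variables, with bounded fourth moments. So the covariance
converges to the corresponding covariance for $(\cH_{ct})$. Applying the same
identity to the TASEP and using (A) and (C), we see that this limit is
$\chi\,\E\,\phi((ct)^{2/3}\cX)$. The functions $\phi$ include all tent
functions, whose span is dense in the continuous functions vanishing at
infinity. The limit is a probability measure, so the convergence is in law.
\end{proof}

The next lemma is the usual bound of a resolvent by that of its symmetric part,
which is also used in \cite{BGS}.

\begin{lemma}\label{lem:resolvent}
Let $p$ be any kernel and $\psi(\omega)=\sum_kp(k)(1-\cos k\omega)$. For all
$\ell\ge1$ and $\kappa>0$,
\[
\int_0^\infty e^{-t}\,\E\cos(\kappa X^\ell_t)\,dt
\le\frac1{1+\ell^{3/2}\psi(\kappa/\ell)} .
\]
\end{lemma}

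\begin{proof}
First take $p$ of finite range, on a cycle with the product measure of density
$\rho$, and let $\omega\in\frac{2\pi}N\Z$. The function
$Y=\sum_xe^{i\omega x}(\eta(x)-\rho)$ is an eigenvector of the symmetric part
$S$ of $L_p$, with eigenvalue $-\psi(\omega)$. For $\lambda>0$ let
$u=(\lambda+i\omega v-L_p)^{-1}Y$. Then
\[
\operatorname{Re}\langle u,Y\rangle=\langle u,(\lambda-S)u\rangle
\ge(\lambda+\psi(\omega))\,|\langle u,Y\rangle|^2/\|Y\|^2 ,
\]
so $|\langle u,Y\rangle|\le\|Y\|^2/(\lambda+\psi(\omega))$. By
\eqref{eq:second}, this says that
\[
\Big|\int_0^\infty e^{-\lambda s}\,\E e^{i\omega(X_s-vs)}\,ds\Big|
\le\frac1{\lambda+\psi(\omega)} .
\]
The law of $X_s$ converges under the two approximations described above. So the
bound holds on $\Z$ for every kernel and every $\omega$. Take
$\lambda=\ell^{-3/2}$ and $\omega=\kappa/\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
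We have
$\sum|k|\min(|k|,\ell)p(k)\le2\int_0^\infty\min(r,\ell)\,\bar p(r)\,dr$, and
therefore
\begin{equation}\label{eq:eps}
\limsup_{\ell\to\infty}\eps_p(\ell)\le
8\limsup_{r\to\infty}r^{3/2}\bar p(r).
\end{equation}
So (i) implies (ii), by Theorem~\ref{thm:bound} and (A). Lemma~\ref{lem:second}
shows that (ii) implies (iii).

Assume (iii), and let
$\gamma=\limsup_{\omega\downarrow0}\omega^{-3/2}\psi(\omega)$. Since
$\E\cX^2<\infty$, the left side in Lemma~\ref{lem:resolvent} converges as
$\ell\to\infty$ to a limit which is at least $1-C\kappa^2$. Hence
\begin{equation}\label{eq:contra}
1-C\kappa^2\le\frac1{1+\gamma\kappa^{3/2}}\qquad\text{for all }\kappa>0,
\end{equation}
and letting $\kappa\to0$ forces $\gamma=0$. Finally
\[
\frac r2\int_0^{2/r}\psi(\omega)\,d\omega
=\sum_kp(k)\Big(1-\frac{\sin(2k/r)}{2k/r}\Big)\ge\frac12\,\bar p(r),
\]
which gives (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
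By \eqref{eq:eps}, $\limsup_\ell\eps_{p_m}(\ell)\le6(c_++c_-)/m$. In particular
$\eps_{p_m}$ is bounded for each $m$. Apply \eqref{eq:bound} and (B) at the
scale $1+\ell|x-x'|+\ell|t-t'|^{2/3}$ to get
\[
\E\big(H^\ell_t(x)-H^\ell_{t'}(x')\big)^2
\le C_m\big(|x-x'|+|t-t'|^{2/3}+1/\ell\big).
\]
A diagonal argument over rational points now gives convergent subsequences. Part
(a) follows by letting $\ell\to\infty$ in the second claim of
Theorem~\ref{thm:bound}, and using (A).

For (b), note that for $p_m$ the ratio $\omega^{-3/2}\psi(\omega)$ converges to
a positive limit $\gamma$ as $\omega\downarrow0$. If $\cH^{(m)}$ had the law of
$(\cH_{ct})$, then Lemmas~\ref{lem:second} and \ref{lem:resolvent}, applied
along the defining subsequence, would give \eqref{eq:contra}. This fails for
small $\kappa$.
\end{proof}

Since Theorem~\ref{thm:bound} is uniform in the kernel, it also applies when the
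asymmetry is weak. For $3/2<\alpha<2$, consider the kernels
$p(k)=\delta_1(k)+M^{\alpha-3/2}|k|^{-1-\alpha}$. This is the regime in which
the fractional Burgers equation of index $\alpha$ appears at scale $M$
\cite[Section~6.2]{GJ}. Here $\limsup_M\eps_p(MR)\le CR^{3/2-\alpha}$. So any
limit of $H^M$ as $M\to\infty$ converges to $\cH$ when it is viewed at a scale
$R\to\infty$.

\section{Open problems}\label{sec:open}
%%%%%%%%%%%%%%%%%%%%%%%

Our proof needs monotone rates in order to give a sign to the terms $Q_k$. We do
not expect the result to need them.

\begin{conj}
Theorem~\ref{thm:main} holds for every kernel whose support generates $\Z$.
\end{conj}

We have also used stationarity throughout.

\begin{conj}
For the rates \eqref{eq:power} with $\alpha>3/2$ and $c_+>c_-$, started with all
particles to the left of all vacant sites, the current has GUE Tracy--Widom
fluctuations.
\end{conj}

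The occupation times studied in \cite{BGS} depend on $\P(X_t=0)$. To determine
their variance one would need a local version of Theorem~\ref{thm:main}(iii),
which we have not proved.

Finally, what are the critical fields $\cH^{(m)}$? For the TASEP, the stationary
coupling of two densities is given by collapsing. Is there a deformation of the
collapsing procedure, depending on $m$, that describes this coupling at
$\alpha=3/2$?

\end{document}
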